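\documentclass[USenglish,a4paper,11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,tcolorbox,algorithm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\subsetsum}{\textsc{Unbounded SubsetSum}}
\newcommand{\frobenius}{\textsc{Frobenius}}
\newcommand{\gapfrob}{\textsc{Gap-Frobenius}}

\title{On the Approximability of the Frobenius Problem:\\ A Sharp Threshold at Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given coprime positive integers $a_0,\ldots,a_n$, the Frobenius number $F$ is the largest integer that is not a nonnegative integral combination of them. Deciding whether one given number is such a combination is NP-complete, whereas computing $F$ is known to be hard for the second level of the polynomial hierarchy.

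We classify the approximation of $F$ for every constant factor $\gamma>1$. For $\gamma<2$ the gap problem is $\Pi_2^P$-complete. For $\gamma\geq 2$ it is NP-hard and lies in AM. Hence, unless the polynomial hierarchy collapses, the Frobenius problem reduces to the unbounded subset sum problem by a randomized reduction exactly when an error factor of at least $2$ is allowed.

The same proof shows that approximating the covering radius of a binary linear code within $2-\eps$ is $\Pi_2^P$-hard. Guruswami, Micciancio and Regev proved this for some constant above $1$ and placed the factor $2$ in AM, so our result closes the gap between their bounds.
\end{abstract}

\section{Introduction}
Let $2\leq a_0<a_1<\ldots<a_n$ be integers with greatest common divisor $1$, called \emph{coins}. A target $t$ is \emph{feasible} if the integer program
\begin{align}\label{IP}
a_0x_0+\ldots+a_nx_n=t,\qquad x\in\ZZ_{\geq0}^{n+1}
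\end{align}
has a solution. Deciding this is the \subsetsum{} problem. The \frobenius{} problem asks for the largest infeasible target $F$, which satisfies $1\leq F<a_n^2$. If $a[r]$ denotes the smallest feasible target congruent to $r$ modulo $a_0$, then
\begin{align}\label{eq:table}
F=\max_r a[r]-a_0
\end{align}
by Brauer and Shockley~\cite{BS}.

Klein~\cite{Klein} asked how the complexities of these two problems, and of computing the whole table $a[\cdot]$, relate to each other. He showed that all three are subquadratically equivalent when time is measured in terms of $a_0$. In this paper the numbers are encoded in binary. Then \frobenius{} has one quantifier more than \subsetsum: the statement $F<b$ says that \emph{every} $t\in[b,b+a_0)$ has \emph{some} solution. We determine how much accuracy one has to give up in order to remove this quantifier.

\begin{tcolorbox}
$\gapfrob_\gamma$

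\textbf{Input:} Coins $a_0,\ldots,a_n$ and an integer $b\geq1$, in binary.\\
\textbf{Objective:} Accept if $F<b$ and reject if $F\geq\gamma b$.
\end{tcolorbox}

Our reductions pass through groups. For a generating set $A$ of a finite abelian group $G$, the \emph{diameter} is the least $D$ such that every element of $G$ is a sum of at most $D$ elements of $A$, with repetitions allowed. For $G=\ZZ_N$ and $A=-A$ this is the diameter of a circulant graph. For $G=\ZZ_2^m$ it is the covering radius of the linear code whose parity check matrix has the columns $A$.

\subsection{Related Results}
\subsubsection*{The Frobenius Problem}
Ram\'irez-Alfons\'in~\cite{RA} proved NP-hardness under Turing reductions. For completeness of the exact problem at the second level of the polynomial hierarchy see Matsubara~\cite{Mat} and the recent note of Rothvoss~\cite{Rot}. Kannan~\cite{Kan} gave a polynomial time algorithm for every fixed $n$. We are not aware of an earlier result that excludes a constant factor approximation of $F$.

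Pseudo-polynomial algorithms are well understood. The table $a[\cdot]$ can be computed in time $O(na_0)$~\cite{BL} and in time $\tilde O(a_n)$~\cite{DMZ}. Klein's reduction to $(\min,+)$-convolution has gained new interest through the truly subquadratic algorithm of Alman and Vassilevska Williams~\cite{AVW}. Aggarwal et al.~\cite{AJSW} study how to find a solution of (\ref{IP}) in polynomial time when $t$ is so large that one must exist.

\subsubsection*{Covering Radius}
McLoughlin~\cite{McL} showed that the exact covering radius problem for linear codes is $\Pi_2^P$-complete. The work closest to ours is by Guruswami, Micciancio and Regev~\cite{GMR}. They proved that its gap version is NP-hard for every constant, is $\Pi_2^P$-hard for some constant above $1$, and lies in AM for the factor $2$. To our knowledge the range between that constant and $2$ has remained open. For lattices, Haviv and Regev~\cite{HR} proved $\Pi_2^P$-hardness for factors below $3/2$ in the $\ell_\infty$ norm. A threshold at $2$ of a similar kind is known for the VC dimension~\cite{MU}.

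\subsection{Our Results}
\begin{theorem}\label{thm:main}
Let $\gamma>1$ be a constant.
\begin{enumerate}
\item If $\gamma<2$, then $\gapfrob_\gamma$ is $\Pi_2^P$-complete. This holds even if $a_n/a_0$ is bounded by a constant depending on $\gamma$.
\item If $\gamma\geq2$, then $\gapfrob_\gamma$ is NP-hard and lies in AM.
\end{enumerate}
\end{theorem}

The bound $2$ in the first part is optimal, because a $\Pi_2^P$-hard problem in AM would collapse the polynomial hierarchy~\cite{BHZ}. Moreover, a randomized polynomial time algorithm with an oracle for \subsetsum{} can approximate $F$ within the factor $2$ (Theorem~\ref{thm:two}). Any smaller constant would give $\Pi_2^P\subseteq \mathrm{BPP}^{\mathrm{NP}}$, which also collapses the hierarchy.

The first part of Theorem~\ref{thm:main} is our main contribution. We derive it from the following statement.

\begin{theorem}\label{thm:groups}
For every $\gamma<2$ it is $\Pi_2^P$-hard to distinguish diameter at most $b$ from diameter at least $\gamma b$, for generating sets $A=-A$ of $\ZZ_N$ (with $N$ in binary) and also for generating sets of $\ZZ_2^m$. In particular, approximating the covering radius of a binary linear code within $\gamma$ is $\Pi_2^P$-hard.
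\end{theorem}

In the proof the group is a product of many small \emph{blocks}. Most values of a block cost one unit to produce, and a few \emph{hard} values cost two. A hard value encodes a partial assignment to the universal variables of a formula, which we call a \emph{view}. Cheap generators turn almost all hard values into easy ones, provided that the views come from an assignment that can be extended to a satisfying one.

The difficulty is that the diameter is a maximum over all targets, including those whose views come from no assignment at all. For a gap close to $2$, these targets must also cost only one unit per block. We therefore add generators that repair $k$ blocks at once, at one unit each, if their views contradict each other pairwise. They are almost useless for a consistent target. Lemma~\ref{lem:structure} shows that once they are exhausted, almost all remaining views are explained by a bounded number of assignments.

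The second part of Theorem~\ref{thm:main} is simpler and adapts two ideas of~\cite{GMR} to coins. It also shows that finding a solution of (\ref{IP}) is NP-hard under the promise $t\geq\gamma F$, for every constant $\gamma$ (Corollary~\ref{cor:total}).

\subsection{Hardness Assumptions}
All our reductions are deterministic and run in polynomial time. They rely on three published results. The first strengthens a theorem of Ko and Lin~\cite{KL}.

\begin{theorem}[Haviv, Regev and Ta-Shma~\cite{HRT}]\label{thm:sat}
There are constants $B$ and $\kappa>0$ for which the following problem is $\Pi_2^P$-hard. The input is a 3-CNF formula whose variables are split into universal and existential ones, each occurring at most $B$ times. In a \emph{yes-instance}, every assignment of the universal variables extends to a satisfying assignment. In a \emph{no-instance}, some assignment of the universal variables has only extensions that violate at least a $\kappa$ fraction of the clauses.
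\end{theorem}

\begin{theorem}[Raz~\cite{Raz}]\label{thm:raz}
For all $\kappa'>0$ and $c$ there is $\rho_0<1$ with the following property. If a two-prover one-round game has value at most $1-\kappa'$ and at most $c$ possible answers per prover, then its $r$-fold parallel repetition has value at most $\rho_0^r$.
\end{theorem}

\begin{theorem}[Trevisan~\cite{Tre}]\label{thm:cover}
For every $\gamma$ there is a constant $k$ such that, for set cover instances with sets of size at most $k$, it is NP-hard to distinguish optimum at most $b_0$ from optimum at least $\gamma b_0$.
\end{theorem}

Logarithms and entropies are taken to base $2$.

\section{Complexity of Approximation by a Factor of at Least Two}

\subsection{Coins from Generators}
\begin{lemma}\label{lem:transfer}
Let $A\subseteq\{1,\ldots,N-1\}$ generate $\ZZ_N$ with diameter $D$, and let $W\geq2$ be an integer. The coins $a_0=N$ and $WN+g$ for $g\in A$ are coprime and satisfy
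\[
(W-1)ND\leq F<(W+1)ND .
\]
\end{lemma}
\begin{proof}
The coins are coprime because $A$ generates $\ZZ_N$. Let $d(r)$ be the least number of elements of $A$ with sum $r$ in $\ZZ_N$. Every coin other than $a_0$ lies in $[WN,(W+1)N)$, so $WN\,d(r)\leq a[r]\leq(W+1)N\,d(r)$. The claim follows from (\ref{eq:table}) and $D\geq1$.
\end{proof}

\subsection{Approximating \frobenius{} by \subsetsum}
As in~\cite{GMR}, we test random targets. The classical symmetry $t\mapsto F-t$ tells us where to draw them.

\begin{algorithm}[h]\caption{Testing a threshold $b$ with $s$ samples per scale}\label{alg:test}
\begin{enumerate}
\item For each $j=0,\ldots,\lceil2\log a_n\rceil$, draw $s$ independent uniform integers from $[b,b+2^j)$.
\item Accept if all of them are feasible. Otherwise reject.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:two}
$\gapfrob_2$ lies in AM. With $O(\log^2a_n\log\log a_n)$ calls to an oracle for \subsetsum, a randomized polynomial time algorithm finds an integer $b$ such that $b\leq F\leq2b$ with probability at least $2/3$.
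\end{theorem}
\begin{proof}
If $F<b$, then Algorithm~\ref{alg:test} always accepts. Suppose $F\geq2b$. The targets $t$ and $F-t$ cannot both be feasible, so at least half of the $\ell=F-2b+1$ integers in $[b,F-b]$ are infeasible. For the index $j$ with $\ell\leq2^j<2\ell$, each sample is therefore infeasible with probability at least $1/4$. Hence the algorithm accepts with probability at most $(3/4)^s$. For the AM protocol, Arthur draws the samples with $s=4$ and Merlin supplies a solution for each.

For the second statement, run a binary search between the thresholds $1$ and $a_n^2$ with $s=O(\log\log a_n)$. A rejection at $b$ proves $F\geq b$. With probability at least $2/3$, every acceptance at a threshold $b'$ occurs only when $F<2b'$. The search then ends with an integer $b$ satisfying $b\leq F\leq2b+1$. Output $2b+1$ if this target is infeasible, and $b$ otherwise.
\end{proof}

\subsection{Hardness for Every Constant}
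The following reduction carries the set cover construction of~\cite{GMR} over to cyclic groups.

\begin{theorem}\label{thm:np}
$\gapfrob_\gamma$ is NP-hard for every constant $\gamma$.
\end{theorem}
\begin{proof}
We may assume that $\gamma$ is an integer. Take an instance from Theorem~\ref{thm:cover} with gap $3\gamma$ and ground set $\{1,\ldots,m\}$. Let $p_1,\ldots,p_m$ be the first $m$ primes, put $N=\prod_ip_i$, and identify $\ZZ_N$ with $\prod_i\ZZ_{p_i}$. Let $A$ consist of all nonzero elements whose support is contained in one of the given sets. Since these sets have constant size, $A$ has polynomial size.

A cover by $c$ sets writes every element as a sum of at most $c$ generators. Conversely, the generators in any sum equal to $(1,\ldots,1)$ yield a cover. So the diameter equals the optimum. Apply Lemma~\ref{lem:transfer} with $W=2$ and put $b=3Nb_0$. Optimum at most $b_0$ gives $F<b$, and optimum at least $3\gamma b_0$ gives $F\geq\gamma b$.
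\end{proof}

\begin{corollary}\label{cor:total}
Let $\gamma>1$ be a constant. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial time algorithm finds a solution of (\ref{IP}) on all instances with $t\geq\gamma F$.
\end{corollary}
\begin{proof}
In the reduction above, let $t\in[\gamma b,\gamma b+N)$ have residue $(1,\ldots,1)$. If the optimum is at most $b_0$, then $t\geq\gamma F$ and the algorithm finds a solution. Any solution uses at most $t/(2N)<3\gamma b_0$ coins other than $a_0$, so none exists if the optimum is at least $3\gamma b_0$.
\end{proof}

\section{Complexity of Approximation by a Factor Below Two}

\subsection{Structural Properties of Views}
Let $X$ and $\Omega$ be finite sets and let $x\colon\Omega\to X$ be a map. Later $X$ will be the set of variables of a formula and $\Omega$ the set of their occurrences. For an integer $q$, the elements $e=(e_1,\ldots,e_q)$ of $E=\Omega^q$ are called \emph{blocks}.

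A \emph{view} at a block $e$ is a vector $v\in\{0,1\}^q$, where $v_j$ is read as a value for $x(e_j)$. A view $v$ at $e$ and a view $v'$ at $e'$ \emph{conflict} if there is an index $j$ with $x(e_j)=x(e'_j)$ and $v_j\neq v'_j$. A \emph{profile} is a tuple $g=(g_1,\ldots,g_q)$ of maps $g_j\colon X\to\{0,1\}$. For a parameter $\eta$, the view $v$ at $e$ is \emph{close} to $g$ if $v_j=g_j(x(e_j))$ for all but at most $\eta q$ indices $j$.

The next lemma is in the spirit of direct product testing with small acceptance probability~\cite{DG,IKW}. Our hypothesis is a worst-case one, which allows a short proof by entropy. It is essential that $K$ does not depend on $q$.

\begin{lemma}\label{lem:structure}
Let $k\geq2$ be an integer, $0<\eps,\eta<1$, $q\geq8\log(k/\eps)/\eta^2$ and $K=\lceil4k^4/\eps^2\rceil$. Suppose each block of a set $U\subseteq E$ carries one view, and no $k$ of these views conflict pairwise. Then there are at most $K$ profiles such that all but at most $\eps|E|$ of the views are close to one of them.
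\end{lemma}
\begin{proof}
The hypothesis passes to subsets of $U$. It is therefore enough to show that, if $|U|\geq\eps|E|$, some profile is close to at least $\eps^2|E|/(4k^4)$ of the views. We can then remove these blocks and repeat.

Let $e$ be uniform in $U$, let $V$ be its view, and put $S_j=x(e_j)$. For $J\subseteq\{1,\ldots,q\}$ we write $\bar J$ for the complement and $V_J,S_J,e_J$ for restrictions. Two blocks with equal $S_J$ and different $V_J$ have conflicting views. Hence
\begin{align}\label{eq:few}
\text{for every $J$ and every value of $S_J$, fewer than $k$ values of $V_J$ occur.}
\end{align}
In particular $f(J):=H(V_J\mid S_J)\leq\log k$.

\medskip\noindent\textbf{Claim:} There is a set $J$ with $|J|\leq\eta q/2$ and
\[
\sum_{j\in\bar J}H(V_j\mid S_j,S_J,V_J)\leq\eta q/2 .
\]
Start with $J=\emptyset$ and add an index as long as this increases $f$ by more than $\eta/4$. The process stops with $|J|\leq4\log k/\eta\leq\eta q/2$. For $j\in\bar J$, the chain rule gives
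\begin{align}\label{eq:chain}
H(V_j\mid S_j,S_J,V_J)&=f(J\cup\{j\})-f(J)+I(V_J;S_j\mid S_J)\notag\\
&\leq\eta/4+I(V_J;S_j\mid S_J).
\end{align}
Since $S_j$ is a function of $e_j$, we have $I(V_J;S_j\mid S_J)\leq\log|\Omega|-H(e_j\mid S_J,V_J)$. Furthermore,
\begin{align*}
\sum_{j\in\bar J}H(e_j\mid S_J,V_J)&\geq H(e_{\bar J}\mid S_J,V_J)\geq H(e_{\bar J}\mid S_J)-\log k\\
&\geq H(e_{\bar J}\mid e_J)-\log k\geq|\bar J|\log|\Omega|-\log(k/\eps).
\end{align*}
The last step uses $H(e)\geq\log(\eps|\Omega|^q)$ and $H(e_J)\leq|J|\log|\Omega|$. So the information terms in (\ref{eq:chain}) add up to at most $\log(k/\eps)\leq\eta q/4$, which proves the claim.

\medskip
Call $c=(S_J,V_J)$ the \emph{context} of a block. For $j\in\bar J$ let $g^c_j(z)$ be a most likely value of $V_j$ given the context $c$ and $S_j=z$. Complete $g^c$ to a profile arbitrarily. Guessing a bit in this way fails with probability at most half of its conditional entropy. By the claim, the expected number of $j\in\bar J$ with $V_j\neq g^c_j(S_j)$ is at most $\eta q/4$. Let $U'$ consist of the blocks of $U$ with at most $\eta q/2$ such errors. By Markov's inequality, $|U'|\geq\eps|E|/2$.

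It remains to replace the varying context by a fixed one. Arrange $E$ as a matrix with rows $e_J$ and columns $e_{\bar J}$. Using (\ref{eq:few}), number the values of $V_J$ that occur for each value of $S_J$, and do the same for $\bar J$. This gives each block one of at most $k^2$ pairs of numbers. Let $U''\subseteq U'$ be a largest set of blocks with the same pair. Its density in $E$ is $\pi\geq\eps/(2k^2)$. On $U''$, the context is constant in each row and $V_{\bar J}$ is constant in each column.

Choose rows $a,a'$ and a column $z$ independently and uniformly. By the Cauchy--Schwarz inequality, both $(a,z)$ and $(a',z)$ lie in $U''$ with probability at least $\pi^2$. Fix a row $a$ for which this bound holds, and let $c$ be its context. For at least $\pi^2|E|$ blocks $(a',z)\in U''$, the values $S_{\bar J}$ and $V_{\bar J}$ equal those of the block $(a,z)\in U''$. Their views disagree with $g^c$ at no more than $\eta q/2$ indices of $\bar J$. As $|J|\leq\eta q/2$, they are close to $g^c$.
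\end{proof}

\subsection{A Game with Views}
Fix a formula from Theorem~\ref{thm:sat} with variable set $X$, and assume that every variable occurs. By repeating literals we give each clause exactly three slots. Let $\Omega$ be the set of all slots. For $\omega\in\Omega$ let $C(\omega)$ be its clause and $x(\omega)$ its variable.

We use the standard clause--variable game with one additional test. Let $\alpha$ be an assignment to the variables of $C(\omega)$, stored in three bits, and let $\beta$ and $v$ be bits. The triple $(\alpha,\beta,v)$ \emph{passes} at $\omega$ if
\begin{itemize}
\item $\alpha$ satisfies $C(\omega)$,
\item $\alpha$ gives $x(\omega)$ the value $\beta$, and
\item $\beta=v$ whenever $x(\omega)$ is universal.
\end{itemize}
Regard a block $e\in E=\Omega^q$ as an edge between the \emph{left vertex} $(C(e_j))_{j}$ and the \emph{right vertex} $(x(e_j))_{j}$. All degrees are at most $(3B)^q$. A \emph{left label} is a tuple $\alpha\in(\{0,1\}^3)^q$ and a \emph{right label} is a tuple $\beta\in\{0,1\}^q$. The pair $(\alpha,\beta)$ \emph{accepts} the view $v$ at $e$ if $(\alpha_j,\beta_j,v_j)$ passes at $e_j$ for all but at most $\eta q$ indices $j$. A \emph{labeling} gives each vertex a label of its side, and thus each block a pair of labels.

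\begin{lemma}\label{lem:game}
There are constants $0<\eta<1/2$ and $\rho<1$ such that the following holds for all $q$.
\begin{enumerate}
\item In a yes-instance, for every profile $g$ there is a labeling that accepts, at every block, every view close to $g$.
\item In a no-instance, there are views $v^*(e)$, $e\in E$, no two of which conflict, such that every labeling accepts at most $\rho^q|E|$ of them.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, extend the restriction of $g_j$ to the universal variables to a satisfying assignment $z_j$. Label all vertices according to $z_j$ in coordinate $j$. Then coordinate $j$ passes whenever $v_j=g_j(x(e_j))$.

For the second part, let $y$ be an assignment of the universal variables as in Theorem~\ref{thm:sat}. Extend $y$ by zeros to $X$ and put $v^*_j(e)=y(x(e_j))$. These views do not conflict.

Consider the game in which $\omega$ is uniform, the provers receive $C(\omega)$ and $x(\omega)$, and they win if their answers satisfy that $(\alpha,\beta,y(x(\omega)))$ passes. Let $z$ agree with $y$ on the universal variables and with the second prover's answers on the existential ones. If $z$ violates a clause, then the first prover's answer either violates it too or differs from $z$ in one of its slots. In both cases some slot of the clause fails. So the value of the game is at most $1-\kappa/3$.

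Fix a labeling and a set $J$ of coordinates. After fixing $e_{\bar J}$, the labeling is a strategy for the $|J|$-fold repetition of this game. By Theorem~\ref{thm:raz}, all coordinates in $J$ pass with probability at most $\rho_0^{|J|}$. There are at most $2^{h(\eta)q}$ sets $J$ with $|\bar J|\leq\eta q$, where $h$ is the binary entropy function. Hence the labeling accepts at most a fraction $\rho^q$ of the views, where $\rho=2^{h(\eta)}\rho_0^{1-\eta}$. For a small enough constant $\eta$ we have $\rho<1$.
\end{proof}

\subsection{From the Game to Generators}
In this subsection generators have positive integral costs. The \emph{weighted diameter} is the least $D$ such that every group element is a sum of generators of total cost at most $D$.

\subsubsection*{Parameters}
Fix $0<\eps<1/10$ and the constants $\eta,\rho$ of Lemma~\ref{lem:game}. Define, in this order,
\[
k=\lceil1/\eps\rceil,\quad K=\lceil4k^4/\eps^2\rceil,\quad M=\lceil2K/\eps\rceil,\quad R=2M,\quad T=\lceil(R+2K)/\eps\rceil .
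\]
Choose $q$ so large that Lemma~\ref{lem:structure} applies and $R^2\rho^q\leq\eps$. All these numbers are constants. The number $M$ is the unit of cost from the introduction.

\subsubsection*{The Group}
A \emph{tagged label} $\lambda$ is a left or right label together with a \emph{tag} from $\{1,\ldots,T\}$. The group is $G=\prod_{e\in E}\Gamma_e$. Each $\Gamma_e$ has a distinguished element $\sigma_v$ for every $v\in\{0,1\}^q$ and a distinguished element $\theta_\lambda$ for every tagged label $\lambda$. Let $L$ be the number of these elements and put $Q=2R+8K+1$. There are two versions of the construction.
\begin{itemize}
\item \emph{Cyclic version.} We take $\Gamma_e=\ZZ_{p_e}$, where the $p_e$ are the first $|E|$ primes above $4Q^L$. The distinguished elements are $1,Q,\ldots,Q^{L-1}$. By the Chinese remainder theorem, $G$ is cyclic.
\item \emph{Binary version.} We take $\Gamma_e=\ZZ_2^{L+2}$. The distinguished elements are the first $L$ unit vectors.
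\end{itemize}
Consider integral combinations of the distinguished elements whose coefficients have absolute value less than $Q$. In both versions,
\begin{align}
&\text{such a combination vanishes only if all its coefficients are even,}\label{eq:indep}\\
&\text{fewer than half of the elements of $\Gamma_e$ are such combinations.}\label{eq:small}
\end{align}
In the cyclic version this holds because a combination has absolute value below $Q^L$ as an integer, and is zero only if all coefficients are zero. In the binary version it holds because the combinations form a subgroup of index $4$.

An \emph{expression} for $z\in\Gamma_e$ is an equation
\[
z=\pm\sigma_v+\sum_\lambda n_\lambda\theta_\lambda,\qquad n_\lambda\in\ZZ .
\]
Its \emph{size} is $\sum_\lambda|n_\lambda|$, its \emph{view} is $v$, and its \emph{odd set} is $\{\lambda: n_\lambda\text{ is odd}\}$. By (\ref{eq:indep}), all expressions for $z$ of size at most $R+4K$ have the same view and the same odd set, and $0$ has no such expression. We may therefore speak of the view and the odd set of $z$.

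A value $z\in\Gamma_e$ is \emph{hard} if it has an expression of size at most $R$ whose odd set contains no left and right label that together accept its view at $e$. Tags are ignored for acceptance. All other values are \emph{easy}. The value $0$ is easy, and $z$ and $-z$ are of the same kind. By (\ref{eq:small}), more than half of $\Gamma_e$ is easy. Hence every value is a sum of two easy values.

\subsubsection*{The Generators}
There are three types of generators. Each is zero in all blocks that are not mentioned.
\begin{itemize}
\item \emph{Label generators.} For a vertex $u$, a tagged label $\lambda$ of its side and a sign, the generator has the value $\pm\theta_\lambda$ in every block incident to $u$. Its cost is $\deg(u)$.
\item \emph{Single repairs.} For a block $e$ and an easy value $z$, the generator has the value $z$ in $e$. Its cost is $M$.
\item \emph{Joint repairs.} Take $k$ distinct blocks and one value for each, such that the views of the hard values among them conflict pairwise. The generator has these values. Its cost is $kM$.
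\end{itemize}
We say that a repair \emph{lists} the one or $k$ blocks in its definition. The generators can be written down in polynomial time, they are closed under negation, and their costs are bounded by a constant.

\begin{lemma}\label{lem:yes}
In a yes-instance, the weighted diameter is at most $(1+3\eps)M|E|$.
\end{lemma}
\begin{proof}
Let $\tau=(\tau_e)_{e\in E}$ be any element of $G$. Call a block $e$ \emph{marked} if $\tau_e$ has an expression of size at most $R+2K$. Every marked block carries the view of $\tau_e$.

Choose a maximal family of disjoint $k$-sets of marked blocks whose views conflict pairwise, and call the blocks in these sets \emph{grouped}. The remaining marked blocks satisfy the hypothesis of Lemma~\ref{lem:structure}. So there are at most $K$ profiles such that all but $\eps|E|$ of these blocks have a view close to one of them. For each profile take the labeling from Lemma~\ref{lem:game}. This gives every vertex a set of at most $K$ labels.

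The odd set of a marked value has at most $R+2K\leq\eps T$ elements. By averaging, some tag $t$ appears in the odd set of $\tau_e$ for at most $\eps|E|$ marked blocks $e$. At every vertex, use each of its labels once as a label generator, with tag $t$ and positive sign. These generators cost at most
\[
K\sum_u\deg(u)=2K|E|\leq\eps M|E| .
\]
Let $\tau'$ be what remains of $\tau$ after subtracting them. In each block we have subtracted at most $2K$ distinct elements $\theta_\lambda$. We now write $\tau'$ as a sum of repairs.

\medskip\noindent\textbf{Case: $e$ is not marked.}
Then $\tau'_e$ has no expression of size at most $R$. It is easy, and one single repair produces it.

\medskip\noindent\textbf{Case: $e$ is grouped.}
Then $\tau'_e$ has an expression of size at most $R+4K$ with the same view as $\tau_e$. So the hard values within a group still conflict pairwise. One joint repair produces the whole group, at cost $M$ per block.

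\medskip\noindent\textbf{Case: $e$ is marked and not grouped.}
Suppose that its view is close to one of the profiles and that $t$ does not appear in the odd set of $\tau_e$. Then the odd set of $\tau'_e$ contains every label chosen at the two endpoints of $e$. Among them is a pair that accepts the view. So $\tau'_e$ is easy and one single repair produces it. At most $2\eps|E|$ blocks violate one of the two assumptions, and for each of them we use two single repairs.

\medskip
The repairs cost at most $(1+2\eps)M|E|$ in total.
\end{proof}

\begin{lemma}\label{lem:no}
In a no-instance, the weighted diameter is at least $2(1-2\eps)M|E|$.
\end{lemma}
\begin{proof}
Let $v^*(e)$ be the views from Lemma~\ref{lem:game} and put $\tau_e=\sigma_{v^*(e)}$. Consider a sum of generators that equals $\tau$ and has cost $c$. Counting with multiplicity, let $\ell_e$ be the number of label generators at the two endpoints of $e$, and let $r_e$ be the number of repairs that list $e$. Then
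\[
c=\sum_{e\in E}(\ell_e+Mr_e).
\]

Call $e$ \emph{served} if $\ell_e\leq R$ and some pair of labels used at its endpoints accepts $v^*(e)$. We bound the number of served blocks by the usual random choice of labels~\cite{LY}. Give each vertex a uniformly random label among those used at it, or an arbitrary label if there is none. At a served block, this labeling accepts $v^*(e)$ with probability at least $1/R^2$. By Lemma~\ref{lem:game}, at most $R^2\rho^q|E|\leq\eps|E|$ blocks are served.

Let $e$ be a block that is not served. If $\ell_e>R$, it contributes more than $2M$ to $c$. Otherwise, subtracting the label generators from $\tau_e$ leaves a hard value with view $v^*(e)$, and the repairs listing $e$ must add up to this value. Since $0$ is easy, $r_e\geq1$. If $r_e\geq2$, the block again contributes at least $2M$.

In the remaining case, $r_e=1$ and the one repair has a hard value with view $v^*(e)$ in $e$. It is therefore a joint repair. No two of the views $v^*(e)$ conflict, so a joint repair can play this role for at most one block. Hence there are at most $c/(kM)$ such blocks, and each contributes at least $M$. Altogether
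\[
c\geq2M(1-\eps)|E|-c/k .
\]
Since $1/k\leq\eps$, we obtain $c\geq2M|E|(1-\eps)/(1+\eps)\geq2(1-2\eps)M|E|$.
\end{proof}

\subsection{Hardness of the Covering Radius and of \frobenius}
\begin{proof}[Proof of Theorem~\ref{thm:groups}]
It remains to remove the costs. Let $c_{\max}$ be the largest cost and put $Z=\lceil c_{\max}/\eps\rceil$. Let $A$ consist of all nonzero sums of generators of total cost at most $Z$. Since $Z$ is a constant, $A$ can be computed in polynomial time, and $A=-A$.

Let $D$ be the weighted diameter and $D'$ the diameter with respect to $A$. Clearly $D'\geq D/Z$. Conversely, a sum of generators can be cut greedily into parts of cost at most $Z$, all but one of which cost more than $Z-c_{\max}\geq(1-\eps)Z$. Hence $D'\leq D/((1-\eps)Z)+1$.

Formulas of bounded size can be decided directly, so we may assume that $\mu:=M|E|/Z\geq2/\eps$. Put
\[
b=\Big\lceil\frac{1+3\eps}{1-\eps}\,\mu\Big\rceil+1\leq\Big(\frac{1+3\eps}{1-\eps}+\eps\Big)\mu .
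\]
By Lemma~\ref{lem:yes}, a yes-instance gives $D'\leq b$. By Lemma~\ref{lem:no}, a no-instance gives $D'\geq2(1-2\eps)\mu$, which is at least $\gamma b$ for small enough $\eps$. The cyclic version yields the statement for $\ZZ_N$, where $N=\prod_ep_e$ has polynomially many bits. The binary version yields the statement for $\ZZ_2^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second part follows from Theorems~\ref{thm:two} and~\ref{thm:np}. Let $\gamma<2$. The problem lies in $\Pi_2^P$, because $F<b$ holds if and only if every $t\in[b,b+a_0)$ is feasible.

Choose $\gamma'\in(\gamma,2)$ and an integer $W\geq 2$ with $\gamma'(W-1)/(W+1)\geq\gamma$. Take a cyclic instance of Theorem~\ref{thm:groups} with gap $\gamma'$ and threshold $b_0$. Form the coins of Lemma~\ref{lem:transfer} and put $b=(W+1)Nb_0$. Diameter at most $b_0$ gives $F<b$. Diameter at least $\gamma'b_0$ gives $F\geq(W-1)N\gamma'b_0\geq\gamma b$. All coins are smaller than $(W+1)a_0$.
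\end{proof}

\section{Conclusion}
Approximating the Frobenius number is NP-hard for every constant factor. It is hard for the second level of the polynomial hierarchy for factors below $2$ and, unless the hierarchy collapses, for no others. The same threshold governs the covering radius of binary linear codes.

Our results concern binary encodings and do not improve any exact pseudo-polynomial running time. It would be interesting to know whether some constant factor can be achieved in time $a_0^{1-\eps}n^{O(1)}(\log a_n)^{O(1)}$, and for which growing factors the problem stays NP-hard.

The proof also does not extend to the covering radius of lattices. Kannan~\cite{Kan} identified $F+a_0+\ldots+a_n$ with the covering radius of a simplex, but in our instances the sum of the coins dominates $F$. Whether $2$ is the threshold for lattices as well, for example in the $\ell_\infty$ norm, is not decided by our methods.

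\end{document}
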